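\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Milnor numbers and the Hodge index theorem]{Milnor numbers of complete intersection surfaces and the Hodge index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an isolated complete intersection surface singularity with Milnor number $\mu$, geometric genus $p_g$, and multiplicity $m$. We prove the following inequalities and determine when they are equalities:
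\begin{enumerate}[1.]
\item $\mu\ge 4p_g+m-1$, in any embedding dimension.
\item $\mu\ge 6p_g+m-1$, when $X$ is a hypersurface.
\end{enumerate}
The first settles the conjecture of Kerner and N\'emethi that $\mu>4p_g$. The second settles the two-dimensional case of a conjecture of Yau, with no assumption of weighted homogeneity. The proof applies the Hodge index theorem to the variety of critical points of linear functions on $X$.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $X\subseteq(\mathbb{C}^{r+2},0)$ be a surface germ with an isolated singular point, defined by $r\ge1$ functions $f_1,\dots,f_r$ vanishing to order at least two. The \emph{Milnor number} $\mu$ is the second Betti number of the Milnor fiber of $X$. The \emph{geometric genus} is
\[
p_g=\dim H^1(S,\OO_S),
\]
where $S\to X$ is any resolution. The problem of bounding the second invariant by the first goes back to Durfee \cite{Durfee}. Our aim is to find the sharp bounds by a method with a parallel in the study of log-concave sequences.

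In \cite{Huh}, Huh proves inequalities among the $h$-numbers of a matroid in two steps. He realizes the numbers as degrees of the variety formed by the critical points of all master functions of an arrangement. He then uses the log-concavity of such degrees, which comes from the Hodge index theorem. Parts of our argument resemble these two steps, with the linear functions on $X$ in place of master functions.

The Hodge index theorem will be needed in a local and explicit form. Let $A=\sum_iE_i$ be the reduced exceptional curve of a resolution of $X$. A \emph{cycle} is a linear combination of the $E_i$, and for two cycles we write
\[
\ip{D}{D'}=-D\cdot D'.
\]

\begin{theorem}\label{Hodge}
Let $Z=\sum_i m_iE_i$ be a cycle with positive coefficients such that the numbers $d_i=\ip{Z}{E_i}$ are nonnegative and not all zero. For every real cycle $D=\sum_ia_iE_i$,
\[
\ip{D}{D}=\sum_{i<j}(E_i\cdot E_j)\frac{(m_ja_i-m_ia_j)^2}{m_im_j}+\sum_i\frac{d_ia_i^2}{m_i}.
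\]
In particular, the form is positive definite. The first sum vanishes only when $D$ is proportional to $Z$.
\end{theorem}

This is classical \cite{Mumford}. It follows by substituting $-m_iE_i^2=d_i+\sum_{j\ne i}m_jE_i\cdot E_j$, and from the connectedness of $A$.

We write $m$ for the multiplicity of $X$, and $\mu'$ for the Milnor number of a general hyperplane section of $X$. Durfee conjectured that $\mu\ge6p_g$ for all $r$. Kerner and N\'emethi found counterexamples for every $r\ge2$. They conjectured that the correct inequality in arbitrary codimension is
\[
\mu>4p_g,
\]
and verified this for homogeneous singularities \cite{KN1,KN2}. For hypersurfaces, Xu and Yau proved $\mu\ge 6p_g+m-1$ in the weighted homogeneous case \cite{XuYau}. A conjecture of Yau predicts the same inequality for every isolated singularity in $\mathbb{C}^3$, with equality exactly for semi-homogeneous functions; see \cite{CLYZ}. Our main result proves both statements.

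\begin{theorem}\label{main}
Let $X$ be an isolated complete intersection surface singularity.
\begin{enumerate}
\item We have $\mu\ge4p_g+m-1$. Equality holds if and only if the quadratic parts of $f_1,\dots,f_r$ define a smooth complete intersection curve in $\mathbb{P}^{r+1}$.
\item If $r=1$, then $\mu\ge6p_g+m-1$. Equality holds if and only if the leading form of $f_1$ defines a smooth curve in $\mathbb{P}^2$.
\end{enumerate}
\end{theorem}

The coefficient $4$ cannot be increased independently of $r$. The proof also finds the best asymptotic coefficient for each fixed $r$. It is the constant $C_r=12(r+1)/(3r+1)$ of \cite{KN2}.

\begin{theorem}\label{codim}
Let $X$ be as above.
\begin{enumerate}
\item We have $C_r\,p_g<\mu+\frac{r-1}{3r+1}\,\mu'$.
\item For fixed $r$, the limit inferior of $\mu/p_g$ as $p_g\to\infty$ is $C_r$.
\end{enumerate}
\end{theorem}

\begin{remark}
The closest earlier results are those of Koll\'ar--N\'emethi and Enokizono. The former prove Durfee-type inequalities for smoothable Gorenstein singularities whose resolution has a unimodular intersection form \cite{KolNem}. Enokizono treats all complete intersections, using slope inequalities for fibered surfaces \cite{Eno1,Eno2}. His bounds involve $\mu-\chi(A)$ in place of $\mu$, where $\chi(A)$ is the Euler characteristic of the exceptional curve of the minimal resolution. They give a conjectured inequality when $\chi(A)$ is not too negative. For the cone over a curve of genus $g$, one has $\chi(A)=2-2g$. Theorem \ref{main} makes no assumption on the resolution or on the equations.
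\end{remark}

We record two consequences for other invariants of $X$.

\subsection{The signature of the Milnor fiber}

Let $\sigma$ be the signature of the intersection form of the Milnor fiber, and let $\mu_0$ be its nullity. Durfee's formula reads $\sigma=4p_g-\mu-\mu_0$ \cite{Durfee}. His weak conjecture $\sigma\le0$ was proved for hypersurfaces in \cite{KolNem} and for complete intersections in \cite{Eno2}. Theorem \ref{main} shows that the signature stays negative after the nullity is added to it.

\begin{corollary}
The Milnor fiber of $X$ satisfies $\sigma+\mu_0\le1-m$.
\end{corollary}

\subsection{The Tjurina number}

Let $\tau$ be the dimension of the base of the semiuniversal deformation of $X$. Wahl proved that $\mu-\tau\le2p_g$ \cite{Wahl}, and Almir\'on observed that Durfee-type inequalities therefore bound the ratio $\mu/\tau$ \cite{Almiron}. From Theorem \ref{main} we get the following.

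\begin{corollary}
We have $2\tau\ge\mu+m-1$. In particular, $\mu/\tau<2$ in every embedding dimension.
\end{corollary}

\section{Proof of Theorems \ref{main} and \ref{codim}}

Let $(R,\mm)$ be the local ring of $X$, a normal Gorenstein domain. For $1\le k\le r$, let $I_k\subseteq R$ be the $\mm$-primary ideal of maximal minors of the Jacobian matrix of $f_1,\dots,f_k$. Fix a resolution $S\to X$ on which $\mm,I_1,\dots,I_r$ are invertible and $A$ has simple normal crossings. Write
\[
\mm\OO_S=\OO_S(-Z),\qquad Z=\sum_im_iE_i,\qquad d_i=\ip{Z}{E_i}\ge0 .
\]
The coordinate functions define a morphism $\phi:A\to\mathbb{P}^{r+1}$, which is nonconstant on $E_i$ exactly when $d_i>0$.

We use general linear coordinates $x_1,\dots,x_{r+2}$, and put $y=x_{r+1}$ and $z=x_{r+2}$. The strict transform $\widetilde C$ of the curve $C=X\cap\{z=0\}$ is smooth and meets $A$ transversally at smooth points. It meets $E_i$ in $d_i$ points, and each of these corresponds to a branch of $C$ of multiplicity $m_i$. Thus $m=\sum_id_im_i=\ip{Z}{Z}$.

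\subsection{The variety of critical points}

A smooth point $x$ of $X$ is critical for a linear function when that function is a combination of the $df_k(x)$. The \emph{variety of critical points} is the conormal variety
\[
\mathfrak{X}=\overline{\Big\{\Big(x,\Big[\sum_ku_k\,df_k(x)\Big]\Big): x\in X\setminus 0,\ u\ne0\Big\}}\subseteq X\times\mathbb{P}^{r+1}.
\]

Let $\NN_k\subseteq\OO_S^k$ be the subsheaf generated by the columns of the Jacobian matrix of $f_1,\dots,f_k$, and set $\NN_0=0$. Since $I_k\OO_S$ is invertible, Cramer's rule shows that $\NN_k$ is locally free of rank $k$. The projective bundle of $\NN=\NN_r$ is a smooth model of $\mathfrak{X}$. Dropping the last coordinate gives exact sequences
\[
0\longrightarrow\OO_S(-D_k)\longrightarrow\NN_k\longrightarrow\NN_{k-1}\longrightarrow0,
\]
which define integral cycles $D_1,\dots,D_r$. All entries of the Jacobian matrix lie in $\mm$, so $D_k\ge Z$. Put
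\[
J=D_1+\dots+D_r,\qquad\text{so that}\qquad I_r\OO_S=\OO_S(-J).
\]
Note that $\ip{J}{E_i}\ge0$ for all $i$.

The numbers of critical points of a general linear function on the Milnor fibers of $X$ and $C$ are
\[
e_2=\mu+\mu'\qquad\text{and}\qquad e_1=\mu'+m-1.
\]
They are degrees of $\mathfrak{X}$, and can be computed from the cycles $D_k$. This is a form of known results on polar and Buchsbaum--Rim multiplicities \cite{Teissier,KT,Gaffney}; we include a proof.

\begin{proposition}\label{degrees}
We have
\[
e_1=\ip{J}{Z}\qquad\text{and}\qquad 2e_2=\ip{J}{J}+\sum_k\ip{D_k}{D_k}.
\]
\end{proposition}

\begin{proof}
Let $M$ be the matrix of the first $r+1$ columns of the Jacobian matrix of $f_1,\dots,f_r$, and let $\Delta$ be the determinant of the first $r$ columns. The L\^e--Greuel formula \cite{Greuel,Le} states that $e_2$ is the colength in $R$ of the ideal of maximal minors of $M$, and that $e_1$ is the length of $\OO_C/(\Delta)$.

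The bundle $\NN$ has rank $r$ and $A$ is a curve. Hence, in general coordinates, the columns of $M$ generate $\NN$ along $A$, and the first $r$ columns generate it at the finitely many points of $\widetilde C\cap A$. The latter gives $e_1=\sum_id_i\ord_{E_i}(J)=\ip{J}{Z}$.

Let $M^t\subseteq\Sym^tR^r$ be the submodule generated by products of $t$ columns of $M$. The ring $R$ is Cohen--Macaulay of dimension two and $M$ has size $r\times(r+1)$, so the theorem of Buchsbaum and Rim \cite{BR} gives
\[
\operatorname{length}(\Sym^tR^r/M^t)=e_2\,\frac{t^{r+1}}{(r+1)!}+O(t^r).
\]
The columns of $M$ define a proper morphism from the projective bundle of $\NN$ to $\mathbb{P}^r_R$. Therefore
\[
\bigoplus_tH^0(S,\Sym^t\NN)/M^t\qquad\text{and}\qquad\bigoplus_tH^1(S,\Sym^t\NN)
\]
are finitely generated over a polynomial ring in $r+1$ variables over $R$. Both are supported at $\mm$, so their graded pieces have length $O(t^r)$. The length of $H^1(S,\Sym^t\OO_S^r)$ is $O(t^{r-1})$. Up to $O(t^r)$, the displayed length is thus the Euler characteristic of $\Sym^t\OO_S^r/\Sym^t\NN$.

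This sheaf is filtered by the structure sheaves of the cycles $F_a=\sum_ka_kD_k$ with $a\in\mathbb{Z}_{\ge0}^r$ and $|a|=t$. By Riemann--Roch, $\chi(\OO_{F_a})=\frac12\ip{F_a}{F_a}+O(t)$. Since
\[
\sum_{|a|=t}a_ka_l=(1+\delta_{kl})\frac{t^{r+1}}{(r+1)!}+O(t^r),
\]
we obtain $e_2=\sum_{k\le l}\ip{D_k}{D_l}$, as required.
\end{proof}

\subsection{Two local computations}

Let $\omega$ be the generator of the dualizing module of $X$ for which $dx_a\wedge dx_b$ is, up to sign, $\omega$ times the complementary maximal minor of the Jacobian matrix. The divisor of $\omega$ on $S$ is an integral cycle $K$, and it is a canonical divisor. Define
\[
U=Z-A\ge0,\qquad B=J+K+A-2Z=\sum_ib_iE_i.
\]
The ratios $1+b_i/m_i$ are the inner rates studied in \cite{BFP}.

\begin{lemma}\label{forms}
We have $b_i\ge0$, with equality if and only if $d_i>0$. In particular, $\ip{B}{Z}=0$.
\end{lemma}

\begin{proof}
The coefficient of $E_i$ in $J+K$ is the least order of the forms $dx_a\wedge dx_b$ along $E_i$. At a general point of $E_i$, choose coordinates $u,v$ with $E_i=\{u=0\}$, and write $x_a=u^{m_i}g_a(u,v)$. Then
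\begin{equation}\label{wedge}
dx_a\wedge dx_b=u^{2m_i-1}\big(m_i(g_a\partial_vg_b-g_b\partial_vg_a)+O(u)\big)\,du\wedge dv.
\end{equation}
The least order is at least $2m_i-1$. It equals $2m_i-1$ exactly when $\phi=[g(0,v)]$ is nonconstant.
\end{proof}

The next lemma is a version of the classical comparison between a Jacobian determinant and the different.

\begin{lemma}\label{different}
Suppose that $f_k$ vanishes to order at least $n_k$ for each $k$. If $d_i>0$, then
\[
\ord_{E_i}(J)\ge m_i\sum_k(n_k-1)+m_i-1.
\]
\end{lemma}

\begin{proof}
Parametrize a branch of $C$ whose strict transform meets $E_i$ by
\[
y=u^{m_i},\qquad (x_1,\dots,x_r)=u^{m_i}w(u).
\]
The order of $\Delta$ on this branch is $\ord_{E_i}(J)$. Write $f_k(yw,y,0)=y^{n_k}h_k(w,y)$, with $h=(h_1,\dots,h_r)$ holomorphic near $(w(0),0)$. Then
\[
\Delta=y^{\sum_k(n_k-1)}\det(\partial h/\partial w).
\]
It remains to show that the last determinant has order at least $m_i-1$ on the branch.

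Since $h(w(u),u^{m_i})=0$, there is a holomorphic $r\times r$ matrix $P$ with
\[
h(w,u^{m_i})=P(w,u)\,(w-w(u)),
\]
and $P(w(u),u)$ is the value of $\partial h/\partial w$ on the branch. Let $\zeta\ne1$ be an $m_i$-th root of unity. The vector $w(\zeta u)-w(u)$ is not identically zero, because the parametrization is injective, and it is killed by $P(w(\zeta u),u)$. So the function $\det P(w(s),u)$ vanishes on the $m_i-1$ lines $s=\zeta u$. Its restriction to $s=u$ therefore has order at least $m_i-1$.
\end{proof}

\subsection{Laufer's formula}

The formula of Laufer \cite{Laufer}, proved for all smoothings of Gorenstein surface singularities in \cite{Steenbrink}, states that
\[
1+\mu=12p_g+K^2+\chi(A)
\]
on any resolution. Here $\chi(A)$ is the topological Euler characteristic. Define an integer $\Xi$ by
\begin{equation}\label{defect}
12p_g=e_2+\ip{J}{J}-2e_1-\Xi.
\end{equation}
As $1+\mu=e_2-e_1+m$, Laufer's formula becomes
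\begin{equation}\label{Laufer}
\Xi=\ip{J}{J}-\ip{K}{K}+\chi(A)-\ip{J}{Z}-m.
\end{equation}
Both parts of Theorem \ref{main} will follow from lower bounds on $\Xi$.

Let $T$ be any resolution obtained from $S$ by successively contracting $(-1)$-curves $E$ with $Z\cdot E=0$. We allow $T=S$. A subscript $T$ denotes push-forward, and we identify cycles on $T$ with their pull-backs to $S$; thus $Z_T=Z$. Let $p$ run over the points blown up by $S\to T$, including infinitely near points, and let $\varepsilon_p$ be the total transform of the exceptional curve of $p$. The $\varepsilon_p$ are orthonormal, and orthogonal to the cycles on $T$. Write
\[
J=J_T+\sum_p\gamma_p\varepsilon_p,\qquad\gamma_p\in\mathbb{Z}.
\]
Let $\nu_T$ be the sum of the Milnor numbers of the singular points of the curve $A_T$.

\begin{lemma}\label{identity}
We have
\[
\Xi=\sum_p\gamma_p^2+\nu_T+\ip{B_T+U_T}{J_T}+K_T\cdot(B_T+2U_T)+\ip{U_T}{U_T}-2\ip{U_T}{Z}.
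\]
\end{lemma}

\begin{proof}
The number $K^2+\chi(A)$ is the same on $S$ and $T$, and $\ip{J}{J}=\ip{J_T}{J_T}+\sum_p\gamma_p^2$. Dropping the subscript $T$, we have $J+K=B+U+Z$, and hence
\begin{align*}
\ip{J}{J}-\ip{K}{K}&=\ip{B+U+Z}{J}+K\cdot(B+U+Z),\\
\chi(A)&=\nu-K\cdot A+\ip{A}{A},\\
\ip{A}{A}-m&=\ip{U}{U}-2\ip{U}{Z}.
\end{align*}
The second line is the adjunction formula. Substitute the three lines into \eqref{Laufer}.
\end{proof}

Take $T=S$, so that $\nu=\nu_S$ is the number of nodes of $A$. Using $J=B+U+Z-K$ and $\ip{B}{Z}=0$, we get
\begin{equation}\label{onS}
\Xi=K\cdot(2B+3U)+\ip{B+U}{B+U}+\ip{U}{U}-\ip{U}{Z}+\nu.
\end{equation}

\subsection{An average over cycles}

For an integral cycle $F\ge0$, put $H(F)=K\cdot F+\ip{F}{F}$. Let $K_0$ and $F_0$ be the push-forwards of $K$ and $F$ to the minimal resolution. Expanding $F-F_0$ in the total transforms of the exceptional curves over the minimal resolution, with integer coefficients $\beta_q$, gives
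\[
H(F)=K_0\cdot F_0+\ip{F_0}{F_0}+\sum_q(\beta_q^2-\beta_q).
\]
Since $K_0$ is nef, Theorem \ref{Hodge} shows that
\begin{equation}\label{positive}
H(F)\ge0,\qquad\text{and}\qquad H(F)>0\ \text{ if }F\ge A.
\end{equation}
We average this inequality over a family of cycles. Set
\[
F_\theta=\big\lfloor\theta Z+\tfrac13B\big\rfloor,\qquad I=6\int_0^1H(F_\theta)\,d\theta\ge0,\qquad\eta=\sum_id_i\Big(m_i-\frac1{m_i}\Big).
\]
Without the term $\frac13B$, this average is a local analogue of the base change invariants of fibered surfaces studied by Tan \cite{Tan}. The term $\frac13B$ is chosen to make the remainder in the next proof nonnegative.

\begin{proposition}\label{average}
We have $\Xi\ge I-\eta$.
\end{proposition}

\begin{proof}
Let $\psi(x)=x-\lfloor x\rfloor-\frac12$, and let $\mathbb{B}$ be the function of period one equal to $x^2-x+\frac16$ on $[0,1]$. For positive integers $a,b$ with greatest common divisor $g$, the Fourier series of $\psi$ and $\mathbb{B}$ give
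\begin{equation}\label{Fourier}
\int_0^1\psi(a\theta+\alpha)\,\psi(b\theta+\beta)\,d\theta=\frac{g^2}{2ab}\,\mathbb{B}\Big(\frac{b\alpha-a\beta}{g}\Big).
\end{equation}
For a node of $A$ lying on $E_i$ and $E_j$, put
\[
g_{ij}=\gcd(m_i,m_j),\qquad n_{ij}=\frac{m_jb_i-m_ib_j}{g_{ij}}\in\mathbb{Z},\qquad\kappa_{ij}=\frac{g_{ij}^2}{2m_im_j}\,\mathbb{B}\Big(\frac{n_{ij}}3\Big).
\]
We decompose
\[
F_\theta=\big(\tfrac12U+\tfrac13B\big)+\big(\theta-\tfrac12\big)Z-\Psi_\theta,\qquad\Psi_\theta=\sum_i\psi\big(m_i\theta+\tfrac13b_i\big)E_i.
\]
The last two summands have mean zero. We apply \eqref{Fourier}, recalling that $b_i=0$ whenever $d_i>0$ and that $\sum_i\ip{E_i}{E_i}=\ip{A}{A}+2\nu$. This gives
\begin{align*}
\int_0^1\big(\theta-\tfrac12\big)\ip{Z}{\Psi_\theta}\,d\theta&=\sum_i\frac{d_i}{12m_i},\\
\int_0^1\ip{\Psi_\theta}{\Psi_\theta}\,d\theta&=\frac{\ip{A}{A}+2\nu}{12}-2\sum_{\text{nodes}}\kappa_{ij}.
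\end{align*}
Consequently
\begin{multline*}
I=K\cdot(2B+3U)+\tfrac32\ip{U}{U}+2\ip{U}{B}+\tfrac23\ip{B}{B}\\
+\frac m2-\sum_i\frac{d_i}{m_i}+\tfrac12\ip{A}{A}+\nu-12\sum_{\text{nodes}}\kappa_{ij}.
\end{multline*}
Substitute $\ip{A}{A}=m-2\ip{U}{Z}+\ip{U}{U}$ and $\eta=m-\sum_id_i/m_i$, and compare with \eqref{onS}. The result is
\[
\Xi+\eta-I=\tfrac13\ip{B}{B}+12\sum_{\text{nodes}}\kappa_{ij}
=\sum_{\text{nodes}}\frac{g_{ij}^2}{m_im_j}\Big(\frac{n_{ij}^2}{3}+6\,\mathbb{B}\Big(\frac{n_{ij}}3\Big)\Big).
\]
The second equality is Theorem \ref{Hodge} applied to $B$. For an integer $n$, the number $n^2/3+6\,\mathbb{B}(n/3)$ equals $n^2/3+1$ if $3$ divides $n$, and $(n^2-1)/3$ otherwise. It is nonnegative in both cases.
\end{proof}

\subsection{Complete intersections}

We prove the first part of Theorem \ref{main}. Since $\mu-m+1=e_2-e_1$, Proposition \ref{degrees} and \eqref{defect} give
\begin{equation}\label{four}
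3(\mu-4p_g-m+1)=\Xi+\sum_k\ip{D_k}{D_k-Z}.
\end{equation}
Write $G_k=D_k-Z=\sum_ic_{ki}E_i$. The $c_{ki}$ are nonnegative integers, so Theorem \ref{Hodge} yields
\begin{equation}\label{Gk}
\ip{D_k}{G_k}=\ip{G_k}{G_k}+\ip{Z}{G_k}\ge\sum_id_i\Big(\frac{c_{ki}^2}{m_i}+c_{ki}\Big)\ge\sum_id_ic_{ki}\Big(1+\frac1{m_i}\Big).
\end{equation}
Lemma \ref{different}, with all $n_k=2$, says that
\begin{equation}\label{sumc}
\sum_kc_{ki}\ge m_i-1\qquad\text{whenever }d_i>0.
\end{equation}
The sum over $k$ in \eqref{four} is therefore at least $\eta$. By Proposition \ref{average},
\[
3(\mu-4p_g-m+1)\ge I\ge0.
\]

Suppose that equality holds. Then $I=0$, and \eqref{Gk} and \eqref{sumc} are equalities. So each $G_k$ is proportional to $Z$, and $c_{ki}\in\{0,1\}$ whenever $d_i>0$. Assume that some $G_k$ is nonzero, and choose $i$ with $d_i>0$. Then $G_k=Z/m_i$, and equality in \eqref{sumc} forces $m_i\ge2$. For $1/m_i\le\theta\le1$ we have $F_\theta\ge G_k\ge A$. This gives $I>0$ by \eqref{positive}, a contradiction.

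Hence $J=rZ$. Let $V\subseteq\mathbb{P}^{r+1}$ be the scheme defined by the quadratic parts of the $f_k$. It contains the curve $\phi(A)$. The equality $J=rZ$ says that the Jacobian matrix of these quadrics has rank $r$ at every point of $\phi(A)$. So $V$ is a smooth curve near $\phi(A)$, and $\phi(A)$ is open and closed in $V$. An intersection of $r$ hypersurfaces in $\mathbb{P}^{r+1}$ is connected, so $V=\phi(A)$ is smooth.

For the converse, suppose more generally that all $f_k$ have order $d$, and that their leading forms define a smooth complete intersection curve. We may take $S$ to be the blow-up of the origin. Then $A=Z$ is smooth, $U=B=0$, and \eqref{onS} shows that
\begin{equation}\label{cone}
\Xi=0,\qquad D_k=(d-1)Z.
\end{equation}
When $d=2$, the right side of \eqref{four} vanishes. This proves the first part of Theorem \ref{main}.

We turn to Theorem \ref{codim}. By positive definiteness, $\ip{J}{J}\le r\sum_k\ip{D_k}{D_k}$. Proposition \ref{degrees} and the Cauchy--Schwarz inequality then give
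\begin{equation}\label{convex}
\frac{e_1^2}{m}\le\ip{J}{J}\le\frac{2r}{r+1}\,e_2.
\end{equation}
This is the local counterpart of the log-concavity in \cite{Huh}. Together with \eqref{defect} and Proposition \ref{average}, it shows that
\[
12p_g\le\frac{3r+1}{r+1}(\mu+\mu')-2\mu'-(2m-2-\eta).
\]
As $\eta<m\le2m-2$, the first assertion follows.

For the second, fix $r$. Let $\delta$ be the delta invariant of $C$, and let $\rho\le m$ be its number of branches. The formula $\mu'=2\delta-\rho+1$ of \cite{BG} gives $e_1\ge2\delta$. For $t\ge1$, compare the colengths of $\mm^t$ in $\OO_C$ and in its normalization. Since $C\subseteq\mathbb{C}^{r+1}$, we find
\[
e_1\ge2\delta\ge2tm-2\binom{t+r}{r+1}.
\]
Then \eqref{convex} implies $e_1^2\le e_1e_2/t+O(e_2)$, with a constant depending only on $r$ and $t$. As $t$ is arbitrary, $e_1/e_2\to0$ when $e_2\to\infty$. If $p_g\to\infty$, then $\mu\to\infty$ by Theorem \ref{main}, so $\mu'/\mu\to0$ and $\liminf\mu/p_g\ge C_r$. The singularities in \eqref{cone} satisfy $12p_g=\frac{3r+1}{r+1}e_2-2e_1$, and they attain the limit $C_r$ as $d\to\infty$. \qed

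\subsection{Hypersurfaces}

Let $r=1$. Now $e_2=\ip{J}{J}$, and \eqref{defect} reads
\[
\Xi=2(\mu-6p_g-m+1).
\]
If the leading form of $f_1$ defines a smooth curve, then $\Xi=0$ by \eqref{cone}. We must show that $\Xi>0$ otherwise. For $m=2$, Tomari proved that $\mu\ge8p_g+1$ \cite{Tomari}. In this case $\Xi\le0$ forces $p_g=0$ and $\mu=1$, so $X$ is an ordinary double point. From now on we assume $m\ge3$.

Apply Lemma \ref{identity} to a resolution $T$ on which no $(-1)$-curve satisfies $Z\cdot E=0$. Every exceptional curve $E$ of $T$ then has $K_T\cdot E\ge Z\cdot E$. Indeed, either $K_T\cdot E\ge0$, or $E$ is a $(-1)$-curve and $Z\cdot E\le-1$. Therefore
\begin{equation}\label{h1}
K_T\cdot(B_T+2U_T)\ge-2\ip{U_T}{Z}=-2\sum_id_i(m_i-1).
\end{equation}
Theorem \ref{Hodge} gives
\begin{equation}\label{h2}
\ip{U_T}{U_T}\ge\sum_id_i\frac{(m_i-1)^2}{m_i}.
\end{equation}

Let $L$ be the sum of the $E_i$ with $d_i>0$. None of these curves is contracted in $T$. By Lemma \ref{forms} we have $B_T\ge A_T-L_T$, that is, $B_T+U_T\ge Z-L_T$. Since $J$ pairs nonnegatively with effective cycles,
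\[
\ip{B_T+U_T}{J_T}\ge e_1-\ip{L_T}{J_T}=e_1-\ip{L}{J}-\sum_pa_p\gamma_p,
\]
where $a_p$ is the multiplicity at $p$ of the strict transform of $L_T$. The Milnor number of a plane curve singularity is at least its delta invariant, so $\nu_T\ge\sum_p\binom{a_p}2$. Moreover, $\gamma^2+\binom a2\ge a\gamma$ for all integers $\gamma$ and $a\ge0$. It follows that
\begin{equation}\label{h3}
\sum_p\gamma_p^2+\nu_T+\ip{B_T+U_T}{J_T}\ge e_1-\ip{L}{J}.
\end{equation}

We estimate the two terms on the right. Lemma \ref{different}, with $n_1=m$, gives
\begin{equation}\label{h4}
e_1\ge\sum_id_i(mm_i-1).
\end{equation}
For $d_i>0$, let $s_i$ be the degree of the plane curve $\Gamma_i=\phi(E_i)$. The map $E_i\to\Gamma_i$ has degree $d_i/s_i$, and $m_is_i\le m_id_i\le m$. The partial derivatives of $f_1$ generate $\OO_S(-J)$ and define a map from $E_i$ to the dual plane. By \eqref{wedge}, it sends a general point of $E_i$ to the tangent line of $\Gamma_i$ at the image of that point. The class of $\Gamma_i$ is at most $s_i(s_i-1)$, with equality only if $\Gamma_i$ is smooth. Hence
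\begin{equation}\label{h5}
\ip{E_i}{J}\le d_i(s_i-1),
\end{equation}
with equality only if $\Gamma_i$ is smooth.

Inserting \eqref{h1}--\eqref{h5} into Lemma \ref{identity}, we arrive at
\[
\Xi\ge\sum_{d_i>0}d_i\Big(mm_i-s_i-3m_i+2+\frac1{m_i}\Big).
\]
If $m_i=1$, the expression in parentheses is $m-s_i\ge0$. If $m_i\ge2$, then $s_i\le m/m_i$ shows that it is at least
\[
(m-3)m_i+2-\frac{m-1}{m_i}\ge\frac{3m-7}2>0.
\]
Thus $\Xi\ge0$. If $\Xi=0$, then for every $i$ with $d_i>0$ we have $s_i=m$ and equality in \eqref{h5}. So $\Gamma_i$ is a smooth curve of degree $m$. The leading form of $f_1$ has degree $m$ and vanishes on $\Gamma_i$, so it is an equation of $\Gamma_i$. This completes the proof of Theorem \ref{main}. \qed

\medskip

The cone over a smooth intersection of $r$ quadrics has
\[
m=2^r,\qquad p_g=2^{r-3}r(r-1),\qquad\mu=4p_g+2^r-1,
\]
so the ratio $\mu/p_g$ does approach $4$ as $r$ grows. The conjectures of Kerner--N\'emethi and of Yau also have versions in dimension three and higher. Our proof depends on Laufer's formula and on the intersection form of a surface, and it does not establish those versions.

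\begin{thebibliography}{CLYZ11}

\bibitem[Alm22]{Almiron} P. Almir\'on, \emph{On the quotient of Milnor and Tjurina numbers for two-dimensional isolated hypersurface singularities}, Math. Nachr. \textbf{295} (2022).

\bibitem[BFP22]{BFP} A. Belotto da Silva, L. Fantini, and A. Pichon, \emph{Inner geometry of complex surfaces: a valuative approach}, Geom. Topol. \textbf{26} (2022).

\bibitem[BR64]{BR} D. Buchsbaum and D. Rim, \emph{A generalized Koszul complex. II. Depth and multiplicity}, Trans. Amer. Math. Soc. \textbf{111} (1964).

\bibitem[BG80]{BG} R.-O. Buchweitz and G.-M. Greuel, \emph{The Milnor number and deformations of complex curve singularities}, Invent. Math. \textbf{58} (1980).

\bibitem[CLYZ11]{CLYZ} I. Chen, K.-P. Lin, S. S.-T. Yau, and H. Zuo, \emph{Coordinate-free characterization of homogeneous polynomials with isolated singularities}, Comm. Anal. Geom. \textbf{19} (2011).

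\bibitem[Dur78]{Durfee} A. Durfee, \emph{The signature of smoothings of complex surface singularities}, Math. Ann. \textbf{232} (1978).

\bibitem[Eno17]{Eno1} M. Enokizono, \emph{Durfee-type inequality for hypersurface surface singularities}, arXiv:1704.08807.

\bibitem[Eno21]{Eno2} M. Enokizono, \emph{Durfee-type inequality for complete intersection surface singularities}, Duke Math. J. \textbf{170} (2021).

\bibitem[Gaf96]{Gaffney} T. Gaffney, \emph{Multiplicities and equisingularity of ICIS germs}, Invent. Math. \textbf{123} (1996).

\bibitem[Gre75]{Greuel} G.-M. Greuel, \emph{Der Gauss--Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten}, Math. Ann. \textbf{214} (1975).

\bibitem[Huh15]{Huh} J. Huh, \emph{$h$-vectors of matroids and logarithmic concavity}, Adv. Math. \textbf{270} (2015).

\bibitem[KN12]{KN1} D. Kerner and A. N\'emethi, \emph{A counterexample to Durfee conjecture}, arXiv:1109.4869.

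\bibitem[KN13]{KN2} D. Kerner and A. N\'emethi, \emph{The `corrected Durfee's inequality' for homogeneous complete intersections}, Math. Z. \textbf{274} (2013).

\bibitem[KT94]{KT} S. Kleiman and A. Thorup, \emph{A geometric theory of the Buchsbaum--Rim multiplicity}, J. Algebra \textbf{167} (1994).

\bibitem[KoN17]{KolNem} J. Koll\'ar and A. N\'emethi, \emph{Durfee's conjecture on the signature of smoothings of surface singularities}, with an appendix by T. de Fernex, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017).

\bibitem[Lau77]{Laufer} H. Laufer, \emph{On $\mu$ for surface singularities}, Proc. Sympos. Pure Math. \textbf{30}, Part 1 (1977).

\bibitem[Le74]{Le} L\^e D. T., \emph{Calculation of Milnor number of isolated singularity of complete intersection}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem[Mum61]{Mumford} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES \textbf{9} (1961).

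\bibitem[Ste83]{Steenbrink} J. Steenbrink, \emph{Mixed Hodge structures associated with isolated singularities}, Proc. Sympos. Pure Math. \textbf{40}, Part 2 (1983).

\bibitem[Tan94]{Tan} S.-L. Tan, \emph{On the invariants of base changes of pencils of curves, I}, Manuscripta Math. \textbf{84} (1994).

\bibitem[Tei73]{Teissier} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque \textbf{7--8} (1973).

\bibitem[Tom93]{Tomari} M. Tomari, \emph{The inequality $8p_g<\mu$ for hypersurface two-dimensional isolated double points}, Math. Nachr. \textbf{164} (1993).

\bibitem[Wah85]{Wahl} J. Wahl, \emph{A characterization of quasi-homogeneous Gorenstein surface singularities}, Compositio Math. \textbf{55} (1985).

\bibitem[XY93]{XuYau} Y.-J. Xu and S. S.-T. Yau, \emph{Durfee conjecture and coordinate free characterization of homogeneous singularities}, J. Differential Geom. \textbf{37} (1993).

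\end{thebibliography}

\end{document}
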